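# The variance of the longest common subsequence is linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the optimal alignment score of two independent i.i.d. words of length $n$ has variance of order $n$, unless it is deterministic. This holds for all finite alphabets, letter distributions, scoring functions and gap prices. In particular it proves Waterman's conjecture for the longest common subsequence of two uniform binary words. We also remove the logarithm from Alexander's bound on the convergence of the mean.

## 1. Introduction

Let $X$ and $Y$ be independent i.i.d. sequences over finite alphabets $\mathcal A$ and $\mathcal B$, with letter laws $p$ and $q$ of full support. Given a scoring function $S_0:\mathcal A\times\mathcal B\to\mathbb R$ and a gap price $\delta\in\mathbb R$, the optimal score is
$$L_n=\max\Big\{\sum_{r=1}^k S_0(X_{i_r},Y_{j_r})+\delta(n-k)\Big\},$$
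where the maximum is over $k\ge0$, $i_1<\dots<i_k\le n$ and $j_1<\dots<j_k\le n$. The choice $S_0(a,b)=1_{a=b}$, $\delta=0$ gives the length of the longest common subsequence (LCS). Put $\gamma=\lim EL_n/n$.

### Previous results

For the LCS, Chvátal and Sankoff [7] conjectured that $\operatorname{Var}L_n=o(n^{2/3})$. Steele [16] proved $\operatorname{Var}L_n=O(n)$, and Waterman [17] conjectured linear growth.

Lember, Matzinger and Torres [15, Theorem 3.2] proved a linear lower bound for general scores under a hypothesis: with very high probability, changing a random letter $a$ into $b$ raises the conditional expected score by a fixed amount. That hypothesis is known for asymmetric models with a large gap penalty. Related conditional results appear in [2, 9].

Unconditional linear bounds are known in several biased models:

- the LCS when one letter has probability close to 1 [13, 11];
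- the LCS when a letter is missing from one word [4, 10, 8];
- sufficiently asymmetric binary scores [12].

Deslandes and Houdré [8] proved $\limsup\operatorname{Var}L_n/n>0$ for the binary LCS at some unspecified bias in $(0.096,0.904)\setminus\{1/2\}$. For uniform letters it was not known that the variance tends to infinity [6].

For the mean, the best general bound was $EL_n\ge\gamma n-C\sqrt{n\log n}$ [1, 14].

### New results

**Theorem 1.** *If $\max(S_0,\delta)$ is constant on $\mathcal A\times\mathcal B$, then $L_n$ is deterministic. In every other case there are $c,C>0$ such that*
$$cn\le\operatorname{Var}L_n\le Cn\qquad\text{for all }n\ge1.$$

This removes the hypothesis of [15, Theorem 3.2] in every nondegenerate case. It covers the LCS for every nondegenerate letter law, including the uniform law. It also covers the edit distance, which is $2n-L_n$ for $S_0(a,b)=1+1_{a=b}$ and $\delta=0$. The proof is by contradiction and gives no explicit value of $c$.

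**Theorem 2.** *In all cases, $\gamma n-C\sqrt n\le EL_n\le\gamma n$.*

### Outline

Section 3 proves Theorem 2. We then assume that the variance is $o(n)$ along a subsequence. Sections 4 and 5 show that correlating the words raises the score at an arbitrarily small entropy cost per unit gained. Section 6 dilutes these correlations, and shows that no fixed word beats a random word asymptotically. Section 7 deduces that near-optimal alignments are scarce. A constant run of logarithmic length must then lower the expected score, which gives a contradiction.

Some ideas come from earlier work. Section 3 refines the cutting argument of [1]. Random local modifications are the basic tool of [13, 15]. Long constant runs were used in [3] for a modified letter distribution. Words that outperform random words were found experimentally in [6].

## 2. Preliminaries

Subtract $\delta n$ and put $s=(S_0-\delta)^+$. This reduces the problem to score $s$ and gap price $0$. If $s$ is constant, both theorems are trivial. We therefore assume that $s$ is nonconstant, and scale so that $\max s=1$.

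The Efron–Stein inequality gives the upper bound in Theorem 1. Constant words show that $\operatorname{Var}L_n>0$ for each $n$. For Theorem 1 it remains to prove $\liminf\operatorname{Var}L_n/n>0$.

### Alignments

Write $L(x,y)$ for the optimal score of two words of any lengths. Put $Y(j,k]=Y_{j+1}\cdots Y_k$ and $L_{m,d}=L(X_{\le m},Y_{\le d})$. Inserting a letter raises $L$ by an amount in $[0,1]$, and changing a letter changes $L$ by at most 1.

A *$k$-cut* is a pair of factorizations $x=x_1\cdots x_k$, $y=y_1\cdots y_k$, with empty pieces allowed. We always have $L(x,y)\ge\sum L(x_i,y_i)$. Every factorization of $x$ extends to an *optimal* cut, for which equality holds.

Alignments are planar lattice paths. Exchanging the tails of two paths that meet gives the standard crossing inequality: for $j\le j'\le k'\le k$,
$$L(x,Y(j,k])+L(x,Y(j',k'])\le L(x,Y(j,k'])+L(x,Y(j',k]).\tag{1}$$

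### The limit shape

By superadditivity, $g(u,v)=\lim n^{-1}EL_{\lfloor un\rfloor,\lfloor vn\rfloor}$ exists. It is concave, homogeneous, nondecreasing, and 1-Lipschitz in each variable. Moreover $g(1,1)=\gamma$ and
$$EL_{m,d}\le g(m,d)\le\min(m,d),\qquad E|L_{m,d}-g(m,d)|=o(m+d).$$

A pair $(\alpha,\tau)$ *supports $g$ at slope $\sigma$* if $g(u,v)\le\alpha u+\tau v$ everywhere, with equality at $(1,\sigma)$. Whenever such a pair has been fixed, we write
$$S(x,y)=L(x,y)-\alpha|x|-\tau|y|.$$
A slope $\sigma>0$ is *extreme* if $g(1,\cdot)$ is not affine on any neighbourhood of $\sigma$.

### Standard inequalities

See [5] for the following facts.

- **Bounded differences.** Suppose $F$ depends on $k$ independent variables, each of which changes it by at most 1. Then $Ee^{\lambda(F-EF)}\le e^{\lambda^2k/8}$. For $N$ such functions and $\lambda>0$, it follows that
$$E\max_iF_i\le\frac1\lambda\log\sum_ie^{\lambda EF_i}+\frac{\lambda k}8,\qquad E\max_iF_i\le\max_iEF_i+\sqrt{k\log N}.\tag{2}$$
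- **Change of measure.** With $\chi^2(P'\|P)=\operatorname{Var}_P(dP'/dP)$,
$$|E_{P'}F-E_PF|^2\le\chi^2(P'\|P)\operatorname{Var}_PF.\tag{3}$$
- **Entropy.** Let $Q$ be a product law on words of length $k$. The relative entropy $\mathrm{KL}(P\|Q)$ is superadditive over disjoint sets of coordinates. By Marton's inequality, $P$ and $Q$ have a coupling with expected Hamming distance at most $\sqrt{k\,\mathrm{KL}(P\|Q)/2}$.

We write $I(\cdot\,;\cdot)$ for mutual information. The constant $C$ may change from line to line.

**Lemma 3.**

(a) *As $k/(m+d)\to0$,*
$$E\max\sum_i\big|L(x_i,y_i)-g(|x_i|,|y_i|)\big|=o(m+d),$$
*where the maximum is over all $k$-cuts of $(X_{\le m},Y_{\le d})$.*

(b) *Let $\sigma$ be extreme. Suppose nonnegative vectors $(u_i,v_i)$ have sum $m(1,\sigma)+o(m)$, and $\sum g(u_i,v_i)\ge mg(1,\sigma)-o(m)$. Then $\sum|v_i-\sigma u_i|=o(m)$.*

*Proof.* (a) For a fixed cut, the sum has bounded differences, and its mean is at most $\varepsilon(m+d)+C_\varepsilon k$ for every $\varepsilon>0$. There are $e^{o(m+d)}$ cuts. Apply (2).

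(b) Let $mP_1$ be the sum of the vectors with $v_i>\sigma u_i$, and $mP_2$ the sum of the rest. Every subsequential limit satisfies $P_1+P_2=(1,\sigma)$ and $g(P_1)+g(P_2)=g(1,\sigma)$. If $P_1$ were off the ray of slope $\sigma$, then $g$ would be linear on a cone containing that ray in its interior. ∎

## 3. The mean

Theorem 2 is the case $\sigma=1$ of the following.

**Proposition 4.** *For every $\sigma>0$, $\;EL_{m,\lfloor\sigma m\rfloor}\ge g(m,\sigma m)-C_\sigma\sqrt m$.*

*Proof.* Fix a supporting pair at $\sigma$, and put
$$\varphi(\theta)=\alpha+\tau(\sigma+\theta)-g(1,\sigma+\theta),\qquad\Phi(\theta)=\varphi(\theta)+\varphi(-\theta).$$
The function $\varphi$ is convex, nonnegative and 1-Lipschitz, and $\varphi(0)=0$. Define
$$\theta_r=\max\{\theta\in[0,\sigma/8]:\Phi(2\theta)\le r^{-1/2}\},\qquad w_r=\lfloor r\theta_r\rfloor.$$
Then $\theta_r$ is nonincreasing, and $\theta_r\ge r^{-1/2}/4$ for large $r$. Also
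$$\Phi(\theta)\ge r^{-1/2}\Big(\frac{\theta}{2\theta_r}-4\Big)\qquad(0\le\theta\le\sigma).\tag{4}$$
This is trivial if $\theta_r=\sigma/8$, and follows from convexity otherwise. Set
$$D(r)=E\max_{0\le j,j'\le w_r}\Big[-S\big(X_{\le r},Y(j,\lfloor\sigma r\rfloor+j']\big)\Big].$$

We claim that, for all sufficiently large $r$ and $A$,
$$D(r)\le A\sqrt r\quad\Longrightarrow\quad D(16r)\le A\sqrt{16r}.$$
The claim proves the proposition for powers of 16. Superadditivity and the base-16 expansion then give it for all $m$.

Assume $D(r)\le A\sqrt r$, and write $w=w_r$. For $d\ge-w$, define the window-to-window mean
$$t(M,d)=E\max\big\{S(X_{\le M},Y(j,d+j']):0\le j,j'\le w,\ j\le d+j'\big\}.$$

*Two bounds on $t$.* For an integer $i\ge1$, apply (1) to a path from $[0,w]$ to $d+iw+[0,w]$ and a path from $iw+[0,w]$ to $d+[0,w]$. Whenever both terms are defined, this gives
$$u_i:=t(M,d+iw)+t(M,d-iw)\le2t(M,d).\tag{5}$$
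The same holds for $i\le0$ by symmetry.

Next add $r$ letters of $X$ at each end, and use them to join the two windows to fixed endpoints. This costs at most $2D(r)$ in expectation. With $\bar M=M+2r$, we obtain
$$t(M,d)\le2D(r)+2-\bar M\varphi\big((d-\sigma M)/\bar M\big).\tag{6}$$

*Doubling.* Fix an integer $d_0$ with $|d_0-14\sigma r|\le28r\theta_{16r}$. For $k\ge0$ put
$$M=2^k\cdot14r,\qquad d=2^kd_0,\qquad t_k=\frac{t(M,d)}{2^k\sqrt r},\qquad\bar t_k=\max(t_k,-A).$$
Since $|d-\sigma M|\le2\theta_r\bar M$, the two values of $\varphi$ that (6) contributes to $u_i$ sum to at least $\Phi((|i|w/\bar M-2\theta_r)^+)$. By (4), (5) and $w\ge r\theta_r/2$,
$$u_i\le\sqrt r\,\min\big(2^{k+1}\bar t_k,\ C2^kA-|i|/4\big).$$

Cut a path for $t(2M,2d)$ after $M$ letters of $X$. Its score is at most the maximum of variables indexed by the middle window. These variables have means $u_i$, and each depends on $O(M)$ letters. With $\lambda=(2^kr)^{-1/2}$, the last display gives
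$$\sum_i\exp\big(\lambda(u_i-2^{k+1}\bar t_k\sqrt r)\big)\le C2^kA.$$
Hence (2) yields
$$\bar t_{k+1}\le\bar t_k+C2^{-k/2}(k+\log A).$$
On the other hand, $\liminf t_k\ge-14\sqrt r\,\Phi(2\theta_{16r})\ge-4$. Summing over $k$ gives $\bar t_0\ge-C\log A$. For large $A$ this exceeds $-A$, so
$$t(14r,d_0)\ge-C\sqrt r\log A.\tag{7}$$

*Closing the induction.* Split $16r$ letters of $X$ into parts of lengths $r,14r,r$. Place the offsets $j,j'$ in the definition of $D(16r)$ in windows $[aw,(a+1)w]$ and $[a'w,(a'+1)w]$, where $0\le aw,a'w\le w_{16r}\le32w$.

In the middle part use the best window-to-window path. Its displacement
$$d_0=\lfloor16\sigma r\rfloor-2\lfloor\sigma r\rfloor+(a'-a)w$$
is covered by (7). In each outer part, the worst connection within the given window has expected cost $D(r)$. There are at most $33^2$ pairs $(a,a')$, so (2) gives
$$D(16r)\le2A\sqrt r+C\sqrt r\log A\le4A\sqrt r.\qquad∎$$

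## 4. The standing assumption and a bad letter

For the rest of the paper, assume for a contradiction that
$$\operatorname{Var}L_n=o(n)\quad\text{along an infinite set }\mathcal N.\tag{H}$$
This assumption is symmetric in the two words. By Theorem 2 and Chebyshev's inequality, there is $K_0$ such that
$$P(L_n\le\gamma n-K_0\sqrt n)\to0\quad\text{along }\mathcal N.\tag{8}$$
The supporting pairs at slope 1 are $(\alpha,\gamma-\alpha)$, with $\alpha$ in an interval $[\alpha_1,\alpha_2]$.

**Lemma 5.**

(a) *If $Et(Y_1)\le\gamma$ and $L_n\le\sum_{j\le n}t(Y_j)$ for all $n$, then $t\equiv\gamma$.*

(b) *We have $\gamma<E\max_as(a,Y_1)$, $\;\gamma<E\max_bs(X_1,b)$, and $0<\alpha_1\le\alpha_2<\gamma$.*

*Proof.* Part (a) follows from (8) and the central limit theorem.

For (b), note first that $\gamma<1$. Indeed, a score of $(1-\varepsilon)n$ needs at least $(1-\varepsilon)n$ aligned pairs. The exponential growth rate of the number of such alignments tends to 0 with $\varepsilon$. Each has a score that is a sum of at most $n$ independent terms of mean $Es(X_1,Y_1)<1$, so Hoeffding's inequality applies.

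Now apply (a) to $t(b)=\max_as(a,b)$, whose maximum is 1. This gives the first inequality. Greedy matching gives $g(u,1)\to Et(Y_1)>\gamma$ as $u\to\infty$, which excludes $\alpha_1=0$. The other two claims follow by symmetry. ∎

For $\beta>0$ write $\mathcal E_\beta\xi=\beta^{-1}\log E_Ye^{\beta\xi}$, where only $Y$ is averaged, and let $\mathcal E_0=E_Y$. By superadditivity,
$$g_\beta(u,v)=\lim n^{-1}E\,\mathcal E_\beta L_{\lfloor un\rfloor,\lfloor vn\rfloor}$$
exists, is concave and homogeneous, and dominates the corresponding finite means. It is nondecreasing in $\beta$, and $g_0=g$.

Call $(\alpha,\tau)$ *$\beta$-admissible* if $\alpha+\tau=\gamma$ and $g_\beta(u,v)\le\alpha u+\tau v$ everywhere. Such a pair supports $g$ at slope 1, so $\alpha,\tau>0$. For such a pair define
$$\pi_\beta(x)=\sup_T\mathcal E_\beta S(x,Y_{\le T}),$$
where $T$ ranges over integrable stopping times for $Y$. Restarting at a stopping time shows that $\pi_\beta(xx')\ge\pi_\beta(x)+\pi_\beta(x')$.

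For $|x|=m$ we have $\pi_\beta(x)\le\mathcal E_\beta\max_{d\le m/\tau}S(x,Y_{\le d})$. For $\beta>0$, moving the maximum outside $\mathcal E_\beta$ costs $O(\log m)$. For every $\beta\ge0$, admissibility and (2) therefore give $E\pi_\beta(X_{\le m})\le o(m)$. By superadditivity,
$$E\pi_\beta(X_{\le m})\le0\quad\text{for all }m.\tag{9}$$

**Lemma 6.** *If $\beta\ge0$ and $(\alpha,\tau)$ is $\beta$-admissible, then some $c\in\mathcal A$ satisfies*
$$\mathcal E_\beta(s(c,Y_1)-\alpha)^+<\tau.$$

*Proof.* Put $t_c(b)=(s(c,b)-\alpha)^+-\tau$, and suppose that $\mathcal E_\beta t_c(Y_1)\ge0$ for all $c$.

Consider the following greedy procedure for a word $x$. While the current letter of $x$ is $c$, read $Y$ until a letter $b$ with $s(c,b)>\alpha$ appears. Align this pair and move to the next letter of $x$. Such a $b$ exists because $\tau>0$. Each letter $b$ read contributes $t_c(b)$ to the normalized score.

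For the total contribution $\xi_c$ of one letter $c$, the sign of $\mathcal E_\beta\xi_c$ is that of $\mathcal E_\beta t_c(Y_1)$. This follows by summing a geometric series, or by Wald's identity if $\beta=0$. Hence $\pi_\beta\ge0$. By (9), $\pi_\beta\equiv0$ and $\mathcal E_\beta t_c(Y_1)=0$ for every $c$. In particular the remaining greedy contribution has $\mathcal E_\beta$-value zero from every state. It follows that:

> (∗) If the procedure for $x$ reads all of a word $y$, then $S(x,y)$ is at most the contribution collected on $y$.

Otherwise we could stop at time $|y|$ when $Y$ begins with $y$, and act greedily in all other cases. That would give $\pi_\beta(x)>0$.

Suppose first that $t_c=t$ does not depend on $c$. Then $Et(Y_1)\le0$ and $L_n\le\sum_{j\le n}(\gamma+t(Y_j))$. Lemma 5(a) gives $t\equiv0$. Since $\tau>0$, this makes $s$ constant, a contradiction.

Otherwise, since all the $\mathcal E_\beta t_c(Y_1)$ are equal, there are letters with $t_c(b)>t_{c'}(b)$ and $t_{c'}(b')>t_c(b')$. In particular $s(c,b)>\alpha$ and $s(c',b')>\alpha$.

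- If $s(c',b)\le\alpha$, take $x=c'c^r$ and $y=b^r$. The procedure collects $rt_{c'}(b)$, while $S(x,y)\ge rt_c(b)-\alpha$.
- If $s(c,b')\le\alpha$, argue symmetrically.
- Otherwise take $x=(c'c)^rc'$ and $y=(bb')^r$. The procedure collects $r(t_{c'}(b)+t_c(b'))$, while $S(x,y)\ge r(t_c(b)+t_{c'}(b'))-\alpha$.

Each case contradicts (∗) for large $r$. ∎

## 5. Raising the score is cheap

**Proposition 7.** *For every $\beta>0$, $\;g_\beta(1,1)>\gamma$.*

*Proof.* Suppose not, and let $\beta_*=\sup\{\beta:g_\beta(1,1)=\gamma\}>0$. Since
$$g_\beta(1,1)\ge E\max s(X_1,\cdot)-\beta^{-1}\log(1/\min q),$$
Lemma 5 shows that $\beta_*<\infty$. The function $\beta g_\beta(1,1)$ is convex in $\beta$, hence continuous, so $g_{\beta_*}(1,1)=\gamma$.

Fix a pair supporting $g_{\beta_*}$ at slope 1. It is $\beta$-admissible for every $\beta\le\beta_*$. For $0<\beta\le\beta_*$ define
$$\lambda_\beta(x)=\frac1\beta\log\sum_{d\ge0}E_Ye^{\beta S(x,Y_{\le d})}.$$
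Optimal cuts show that $\lambda_\beta$ is subadditive. Changing one letter changes it by at most 1. Since $S(x,y)\le|x|-\tau|y|$ and $\pi_\beta(x)\ge-|x|$,
$$\pi_\beta(x)\le\lambda_\beta(x)\le\pi_\beta(x)+C\log(|x|+2).\tag{10}$$
Consequently
$$0\le\lambda_\beta(x)+\lambda_\beta(x')-\lambda_\beta(xx')\le C\log(|xx'|+2),\tag{11}$$
$$0\le E\lambda_\beta(X_{\le m})\le C\log(m+2).\tag{12}$$
The lower bound in (12) follows from subadditivity and $E\lambda_\beta(X_{\le n})\ge EL_n-\gamma n=o(n)$.

**Step 1: the standard deviation $v_m$ of $\lambda_\beta(X_{\le m})$ is $O(\log m)$.**

By (11), $v_{2m}\ge\sqrt2\,v_m-C\log m$ for $m\ge2$. Iterating gives
$$\frac{v_{2^km}}{\sqrt{2^km}}\ge\frac{v_m-C'\log m}{\sqrt m}.$$
Suppose the right side is positive for some $m$. Then $v_M\ge c\sqrt M$ for all $M=2^km$. The fourth central moment is $O(M^2)$ by bounded differences. The Paley–Zygmund inequality and (12) then give, for large $M=2^km$,
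$$P\big(\lambda_\beta(X_{\le M})\le-c'\sqrt M\big)\ge c'>0.$$

Fix a large integer $J$. For large $n$, choose such an $M$ with $JM\le n<2JM$. Split $X_{\le n}$ into blocks of length $M$ and a shorter remainder. By subadditivity and independence, with probability at least $(c')^{2J}/2$,
$$\lambda_\beta(X_{\le n})\le-(c'J-C)\sqrt M\le-(K_0+1)\sqrt n.$$
By Markov's inequality, $P_Y\big(L_n-\gamma n\ge\lambda_\beta(X_{\le n})+1/\beta\big)\le1/e$. Together these contradict (8).

**Step 2: if $0<\beta<\beta_*<\beta'$, then**
$$E\lambda_\beta(X_{\le m})\le\big(2/\beta-2/\beta'+o(1)\big)\log m.\tag{13}$$

The idea is to use a rare, high-scoring continuation to mark where to stop.

Since $g_{\beta'}(1,1)>\gamma$, there is a length $b_0$ with $E\,\mathcal E_{\beta'}S(X_{\le b_0},Y_{\le b_0})>0$. Draw $x\sim p^{b_0}$, and then draw $y$ from the law $\rho(y\mid x)\propto q^{b_0}(y)e^{\beta'S(x,y)}$. Put
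$$G_0=ES(x,y),\qquad I_0=E\log\frac{\rho(y\mid x)}{q^{b_0}(y)}.$$
Then $\beta'G_0>I_0$. Also $I_0>0$, since independent words have $ES\le0$.

Concatenate $\lceil2\log m/I_0\rceil$ independent copies, of total length $b=O(\log m)$. By the law of large numbers, a word $x'\sim p^b$ has, with probability $1-o(1)$, an associated set $\mathcal Y\subset\mathcal B^b$ such that
$$\kappa:=q^b(\mathcal Y)=m^{-2+o(1)},\qquad S(x',y)\ge(2/\beta')\log m\quad\text{for all }y\in\mathcal Y.$$

Let $x\sim p^m$ be independent of $x'$. By Step 1 and (12), with probability $1-o(1)$ both $|\lambda_\beta(x)|$ and $|\lambda_{\beta_*}(x)|$ are at most $\log^2m$. Fix $x,x'$ with these properties, and write $S_d=S(x,Y_{\le d})$.

In the sum defining $\lambda_\beta(x)$, the contributions from $d>2m/\tau$ and from $S_d<-\log^3m$ are negligible. So is the contribution from $S_d>\log^3m$, which is at most $\exp(\beta_*\log^2m-(\beta_*-\beta)\log^3m)$. By pigeonhole there are a level $z$ and a residue class $\mathcal D$ modulo $b$ in $[0,2m/\tau]$ such that
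$$e^{\beta z}\sum_{d\in\mathcal D}P(S_d\ge z)\ge m^{-o(1)}e^{\beta\lambda_\beta(x)}.$$

Let $E_d=\{S_d\ge z,\ Y(d,d+b]\in\mathcal Y\}$. Intersect $E_d$ with the event that no later window indexed by $\mathcal D$ lies in $\mathcal Y$. The resulting events are disjoint. Since $m\kappa\to0$, independence gives
$$P\Big(\bigcup_{d\in\mathcal D}E_d\Big)\ge\frac\kappa2\sum_{d\in\mathcal D}P(S_d\ge z).$$
Stop at $d+b$ for the first $d\in\mathcal D$ such that $E_d$ occurs, or after the last window if there is none. This shows that
$$\pi_\beta(xx')\ge\lambda_\beta(x)-\big(2/\beta-2/\beta'+o(1)\big)\log m.$$
For all other $x,x'$, (10) gives $\pi_\beta(xx')\ge\lambda_\beta(x)-C\log m$. Taking expectations and using (9) proves (13).

**Step 3: planting one constant run.**

Take the letter $c$ given by Lemma 6 at $\beta_*$. Choose $\zeta\in(0,\alpha)$ with $\mathcal E_{\beta_*}(s(c,Y_1)-\alpha+\zeta)^+<\tau$. For every word $y$,
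$$L(c^\ell,y)\le(\alpha-\zeta)\ell+\sum_j(s(c,y_j)-\alpha+\zeta)^+.\tag{14}$$
Summing a geometric series gives $\lambda_\beta(c^\ell)\le-\zeta\ell+C_\beta$ for all $0<\beta\le\beta_*$.

Fix $c_0>0$ with $c_0\log(1/\min p)\le1/10$, and put $\ell=\lfloor c_0\log m\rfloor$. Overwrite one of $\lfloor m/\ell\rfloor$ disjoint $\ell$-blocks of $X_{\le m}$, chosen uniformly, with $c^\ell$. The new law has $\chi^2$-divergence at most $m^{1/10}/\lfloor m/\ell\rfloor$ from $p^m$. By (3), (12) and Step 1, the new mean of $\lambda_\beta$ is at least $-o(1)$.

By subadditivity and (13), the same mean is at most
$$\big(4/\beta-4/\beta'-\zeta c_0+o(1)\big)\log m.$$
This is a contradiction when $\beta$ and $\beta'$ are close enough to $\beta_*$. ∎

Now apply Proposition 7 with the two words interchanged and $\beta=1/\eta$, and tilt as in Step 2. For every $\eta>0$ we obtain random words $Z,V$ of a common length $b_0$, and a number $\delta_0>0$, such that
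$$V\sim q^{b_0},\qquad EL(Z,V)=(\gamma+\delta_0)b_0,\qquad I(Z;V)\le\eta\delta_0b_0.\tag{15}$$
The word $Z$ need not be i.i.d. The next section makes this harmless.

## 6. Dilution

We must allow for corners and flat pieces of $g$. Put
$$\psi(h)=\max(\alpha_1h,\alpha_2h),\qquad\hat g(u,v)=\gamma v-\psi(v-u)=\min_{\alpha\in[\alpha_1,\alpha_2]}\big(\alpha u+(\gamma-\alpha)v\big).$$
Then $g\le\hat g$. By Lemma 5, the slopes where equality holds form a compact interval $[\sigma_-,\sigma_+]\subset(0,\infty)$ containing 1. Its endpoints are extreme. If 1 is not extreme, then $\alpha_1=\alpha_2$ and $\sigma_-<1<\sigma_+$. Put $\rho_\pm=\sqrt{\sigma_\pm}$ and $\rho_0=1$.

**Lemma 8.** *Suppose (15) holds with $\eta\ge0$ and $\delta_0>0$. Let $K$ be sufficiently large. For all large $n\in\mathcal N$ there is a law $\mu$ on $\mathcal A^n$ with the following properties, where $G=K\sqrt n$.*

(i) *If $W\sim\mu$ is independent of $Y$, then $|EL(W,Y_{\le n})-EL_n|\le\sqrt n$.*

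(ii) *For every integer $d\in[\rho_-n-2,\rho_+n+2]$, there is a coupling of $W\sim\mu$ and $Y_{\le d}$ such that*
$$EL(W,Y_{\le d})\ge g(n,d)+G,\qquad I(W;Y_{\le d})\le5\eta G.$$

*Proof.* Concatenate copies of $(Z,V)$ to reach a large length $b$, chosen before $K$. We still call the result $(Z,V)$. It satisfies $EL(Z,V)\ge(\gamma+\delta_0)b$ and $I(Z;V)\le\eta\delta_0b$. Put
$$B=\lceil b/\sigma_-\rceil,\qquad h=\Big\lfloor\frac{\delta_0b\sqrt n}{4KB}\Big\rfloor,\qquad r=hB,\qquad N=\lfloor n/r\rfloor.$$
Then $N\delta_0b=(4+o(1))G$.

A *group* is an i.i.d. word of length $r$ in which one slot $(aB,aB+b]$, with $a$ uniform in $\{0,\dots,h-1\}$, is overwritten by a copy of $Z$. Let $\mu$ be the law of $N$ independent groups followed by $n-Nr$ i.i.d. letters.

The slots are disjoint, so a group has $\chi^2$-divergence $C_b/h$ from $p^r$. Thus $\chi^2(\mu\|p^n)\le e^{C_bN/h}$, which is bounded in $n$. Property (i) follows from (3) and (H).

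*A coupling at an extreme slope.* Let $\sigma$ be an extreme member of $\{\sigma_-,1,\sigma_+\}$, and let $1\le N'\le N$. Put
$$b'=\lceil b/\sigma\rceil,\qquad m=N'(r-b+b'),\qquad d'=\lfloor\sigma m\rfloor.$$
Take an i.i.d. word $\tilde W$ of length $m$, independent of $Y$. Divide it into $N'$ equal parts, each with $h$ slots $(aB,aB+b']$. Cut $\tilde W$ at all slot endpoints, and extend this to an optimal cut of $(\tilde W,Y_{\le d'})$. Let $(x_{i,a},y_{i,a})$ be the pieces at slot $a$ of part $i$.

By Lemma 3, the averages over all slots of
$$E\big||y_{i,a}|-b\big|\qquad\text{and}\qquad E\big|L(x_{i,a},y_{i,a})-g(b',b)\big|$$
are $o(b)$ as $b\to\infty$, uniformly in $N'$ and $h$.

Truncate each $y_{i,a}$, or pad it with fresh letters, to get a word $v_{i,a}$ of length $b$. For a fixed cut, these words would be independent with law $q^b$. There are $e^{O(N'h\log b)}$ cuts. Given $\tilde W$, the whole family therefore has relative entropy $O(N'h\log b)$ with respect to the product law.

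Choose independent uniform slots $\mathbf a=(a_1,\dots,a_{N'})$. The $h$ cyclic shifts of $\mathbf a$ partition the slots. By superadditivity of relative entropy, the family $(v_{i,a_i})_i$ has average relative entropy $O(N'\log b)$ given $(\tilde W,\mathbf a)$.

By Marton's inequality, we can couple this family to independent words $V_i\sim q^b$, independent of $(\tilde W,\mathbf a)$, at total expected Hamming distance $O(N'\sqrt{b\log b})$. Independently for each $i$, draw $Z_i$ from the law of $Z$ given $V=V_i$. Replace $x_{i,a_i}$ by $Z_i$.

The resulting word $W'$ has exactly the law of $N'$ independent groups. Data processing, conditionally on $(\tilde W,\mathbf a)$, gives $I(W';Y_{\le d'})\le N'\eta\delta_0b$. Keeping the old cut and using Proposition 4, we get for large $b$
$$\begin{aligned}EL(W',Y_{\le d'})&\ge g(m,d')-C\sqrt m+N'\big[(\gamma+\delta_0)b-g(b',b)-o(b)\big]\\&\ge g(N'r,d')+\tfrac12N'\delta_0b-C\sqrt n.\end{aligned}$$
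The second inequality holds because $g$ is linear between slopes 1 and $\sigma$, and
$$(N'r,d')=N'(r-b)(1,\sigma)+N'b(1,1)+O(N').$$

*General $d$.* The function $g(1,\cdot)$ is affine between consecutive extreme members of $\{\sigma_-,1,\sigma_+\}$. Divide the $N$ groups between at most two such consecutive slopes, and concatenate the independent couplings.

We can make the total length of $Y$ equal to $d+O(r)$. Indeed, a group uses $\sigma r+O(b)$ letters of $Y$, and exactly $r$ if $\sigma=1$. Moreover $\rho_\pm$ lies strictly between 1 and $\sigma_\pm$ unless $\sigma_\pm=1$.

After padding or truncating, the gain over $g(n,d)$ is at least $\frac12N\delta_0b-C(\sqrt n+r)$. This is at least $G$ for large $K$. The mutual information is at most $N\eta\delta_0b\le5\eta G$. ∎

**Corollary 9.**

(a) *There is $\alpha_*\in[\alpha_1,\alpha_2]$ such that $EL(x,Y_{\le d})\le\alpha_*|x|+(\gamma-\alpha_*)d$ for every fixed word $x$ and every $d$.*

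(b) *For every $\eta>0$ there are $n_0$, $G\ge4$ and a law $\mu$ on $\mathcal A^{n_0}$ with two properties. First, an independent $W\sim\mu$ satisfies $EL(W,Y_{\le n_0})\ge\gamma n_0-\eta G$. Second, for every integer $d\in[\rho_-n_0-2,\rho_+n_0+2]$, some coupling satisfies*
$$EL(W,Y_{\le d})\ge g(n_0,d)+G,\qquad I(W;Y_{\le d})\le\eta G.$$

*Proof.* (a) Suppose a fixed word $z$ has $EL(z,Y_{\le|z|})>\gamma|z|$. Apply Lemma 8 with $Z=z$ and $\eta=0$. The coupling in (ii) is then independent, and for $d=n$ it contradicts (i).

So the concave homogeneous function
$$g^*(u,v)=\lim n^{-1}\max_{|x|=\lfloor un\rfloor}EL(x,Y_{\le\lfloor vn\rfloor})$$
satisfies $g^*\ge g$ and $g^*(1,1)=\gamma$. By superadditivity it dominates the finite means. Take a pair supporting $g^*$ at slope 1.

(b) Use (15) with $\eta/5$, Lemma 8 with $K$ large, and Theorem 2. ∎

## 7. The contradiction

### 7.1 Parameters

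Let $W_v$ denote a fresh word with law $p^v$. Let $c$ be the letter given by Lemma 6 for $\beta=0$ and $\alpha=\alpha_2$. The function $\alpha+E(s(c,Y_1)-\alpha)^+$ is nondecreasing. Hence there is $\zeta\in(0,\alpha_1)$ such that
$$E(s(c,Y_1)-\alpha+\zeta)^+\le\gamma-\alpha\qquad\text{for }\alpha\in\{\alpha_1,\alpha_2\}.$$

Put $A=\lceil2/(\gamma-\alpha_2)\rceil$. Call a word in $\mathcal B^{A\ell}$ *typical* if each of its prefixes $y$ satisfies
$$L(c^\ell,y)\le\hat g(\ell,|y|)-\tfrac34\zeta\ell,\qquad EL(W_{|y|},y)\ge\gamma|y|-\tfrac14\zeta\ell.\tag{16}$$
By (14) and bounded differences, there is $\kappa>0$ such that, for large $\ell$, an i.i.d. word is atypical with probability at most $e^{-2\kappa\ell}$.

Choose the remaining constants in this order:

1. $K$ with $K\rho_-/4>4A+4$;
2. $\eta\in(0,\zeta/200)$ with $2\eta K\rho_+<\kappa/2$;
3. $n_0,G,\mu$ from Corollary 9(b);
4. a sufficiently small $\varepsilon>0$;
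5. a sufficiently large integer $k$.

We then let $n\to\infty$, through all integers. The notation $o_P(\ell)$ denotes a quantity whose ratio to $\ell$ tends to zero in probability.

Put $\sigma_*=1$ if 1 is extreme, and $\sigma_*=\sigma_-$ otherwise. With $c_0$ as in Section 5, set
$$\ell=\lfloor c_0\log n\rfloor,\qquad R=\lfloor Kn_0\ell/G\rfloor,\qquad u=kR,\qquad H=\lceil(A+\rho_+)/\sigma_*\rceil\,u.$$
For $e\in\{-,0,+\}$, set
$$J_e=\lfloor\rho_eR/n_0\rfloor,\qquad R_e=n_0J_e,\qquad u_e=u-R+R_e.$$
All these quantities are of order $\ell$, and $GJ_e=(K\rho_e+o(1))\ell$.

Divide $W_u$ into $k$ *strips* of length $R$. Let $\mu_{i,e}$ be the law obtained by replacing strip $i$ with an independent word of law $\mu^{J_e}$. This is a law on words of length $u_e$.

Let $\mathcal F$ consist of the laws $\mu_{i,e}$ and the laws $p^v$ with $v\le H$. Define
$$\Delta(y)=\max_{\vartheta\in\mathcal F}\big|E_{x\sim\vartheta}L(x,y)-E_{x\sim\vartheta,\,Y}L(x,Y_{\le|y|})\big|.$$
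This function has bounded differences, and $E\Delta(Y_{\le d})\le C\sqrt{d\log H}$ by (2).

### 7.2 A balanced environment

**Lemma 10.** *There are $n'\le nH$ and random words $X',X''$, jointly independent of $Y$, with the following properties. Write*
$$\omega=(X',X'',Y),\qquad M(x)=L(X'xX'',Y_{\le n'}),\qquad m(v)=E[M(W_v)\mid\omega].$$

(a) *$EM(x)\le Em(|x|)+o(1)$ uniformly over fixed words with $|x|\le H$. Moreover $EM(c^\ell W_u)=Em(u+\ell)+o(1)$.*

(b) *$m(v)-m(v')\le\psi(v-v')+o_P(\ell)$ uniformly over $v,v'\le H$.*

(c) *$E_{x\sim\mu_{i,e}}[M(x)\mid\omega]\ge m(u_e)-\eta GJ_e-o_P(\ell)$ for all $i,e$.*

*Proof.* Use the pair $(\alpha_*,\gamma-\alpha_*)$ to define $S$. It supports $g$ at $\sigma_*$. Put $n'=\lfloor\sigma_*nH/2\rfloor$.

For a law $\nu$ on words of length at most $H$, let $X^\nu$ be a concatenation of $n$ independent blocks with law $\nu$, and put
$$\Psi(\nu)=ES(X^\nu,Y_{\le n'}).$$
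Corollary 9(a) gives $\Psi\le0$. Let $\nu_0$ be the law of $W_v$ with $v$ uniform on $\{0,\dots,H\}$. Proposition 4 gives $\Psi(\nu_0)\ge-CH\sqrt n$.

Choose $\nu$ to maximize $\Psi(\nu)-n^{9/10}\mathrm{KL}(\nu\|\nu_0)$. Then $\mathrm{KL}(\nu\|\nu_0)\le CHn^{-2/5}$, so by Pinsker's inequality
$$\|\nu-\nu_0\|_{TV}\le n^{-1/6}\tag{17}$$
for large $n$. Mark a uniformly chosen block of $X^\nu$. Let $X'$ and $X''$ be the words before and after it.

*Proof of (a).* Put $\phi(x)=ES(X'xX'',Y_{\le n'})$. Then $\Psi$ is a polynomial with $\partial\Psi/\partial\nu(x)=n\phi(x)$. The maximizer has full support, because the entropy term has infinite slope at the boundary. Lagrange's condition gives, for a constant $\phi_0$,
$$\phi(x)=\phi_0+n^{-1/10}\log\frac{\nu(x)}{\nu_0(x)}.$$
Since $\log(1/\nu_0(x))=O(\ell)$, we have $\phi\le\phi_0+o(1)$.

We also have $\phi\ge\phi_0-o(1)$ outside the set $\{\nu<\nu_0/2\}$. By (17), that set has $\nu_0$-measure at most $2n^{-1/6}$. The oscillation of $\phi$ is at most $2H$. Therefore $\phi$ has mean $\phi_0+o(1)$ under every law bounded by $(H+1)n^{1/10}\nu_0$.

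These laws include those of $c^\ell W_u$ and of every $W_v$ with $v\le H$. This proves (a), and also
$$Em(H)-\alpha_*H=Em(0)+o(1).\tag{18}$$

*A replacement inequality.* Extend the block factorization of $X^\nu$ to an optimal cut $(x_i,y_i)_{i\le n}$. By (17), we can couple these blocks with independent $\nu_0$-blocks so that the expected number that differ is $o(n)$. Each differing block changes the relevant scores and lengths by $O(H)$. Lemma 3 therefore gives
$$\sum_i\Big(\big|L(x_i,y_i)-g(|x_i|,|y_i|)\big|+\big||y_i|-\sigma_*|x_i|\big|\Big)=o_P(nH).$$
Applying (2) to the $e^{O(n\log H)}$ factorizations of $Y_{\le n'}$ gives $\sum_i\Delta(y_i)=o_P(nH)$ as well.

Let $(x,y)$ be the marked pair and $v=|x|$. Its three error terms above are $o_P(\ell)$. By (17) and bounded differences, $M(x)=m(v)+o_P(\ell)$. For every word $x'$,
$$M(x')\ge M(x)-L(x,y)+L(x',y).$$
Hence, simultaneously for all $\vartheta\in\mathcal F$,
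$$E_{x'\sim\vartheta}[M(x')\mid\omega]\ge m(v)-g(v,\sigma_*v)+E_{x'\sim\vartheta,\,Y}L(x',Y_{\le\lfloor\sigma_*v\rfloor})-o_P(\ell).\tag{19}$$

Here $v$ is independent of $\omega$ and within $o(1)$ of uniform in total variation. So, with probability tending to 1, (19) holds for all but $o(\ell)$ values of $v$. Its main terms are Lipschitz in $v$, so it holds uniformly for all $v\le H$.

*Proof of (b).* Taking $\vartheta=p^{v'}$ in (19) gives
$$m(v)-m(v')\le g(v,\sigma_*v)-g(v',\sigma_*v)+o_P(\ell).$$

Suppose first that $\sigma_*=1$. The difference of the $g$-terms is $\psi(v-v')+o(|v-v'|)$ as $v'/v\to1$. Sum along a grid whose spacing is a small fixed multiple of $\ell$, and use the Lipschitz bound near $v=0$. Letting that multiple tend to zero proves (b).

Suppose instead that $\sigma_*=\sigma_-<1$, so that $\psi(h)=\alpha_*h$. The difference of the $g$-terms equals $\alpha_*(v-v')$ when $v'\le v$ and $v'/v$ is close to 1. Thus $m(v)-\alpha_*v$ is nonincreasing up to a uniform error $o_P(\ell)$. By (18), its total decrease has mean $o(1)$, and it is bounded in absolute value by $H$. So this function is constant up to $o_P(\ell)$, which proves (b).

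*Proof of (c).* Use (19) with $\vartheta=\mu_{i,e}$ and $v=\lfloor u_e/\sigma_*\rfloor$. In both cases above,
$$m(v)-g(v,\sigma_*v)=m(u_e)-\gamma u_e+o_P(\ell).$$
By superadditivity and Corollary 9(b), the last expectation in (19) is at least $\gamma u_e-\eta GJ_e-o(\ell)$. ∎

We use two consequences of bounded differences below. First, given $\omega$, the value of $M$ at a word with law in $\mathcal F$ is within $o_P(\ell)$ of its conditional mean. This remains true after averaging over part of the word, and holds simultaneously for $O(\ell)$ such variables. Second, differences of these values are $O(\ell)$, so their $o_P(\ell)$ errors contribute $o(\ell)$ to expectations.

### 7.3 Near-optimal crossing points are scarce

Let $W=W_u$, with strips $w_1,\dots,w_k$. For $0\le j\le n'$ put
$$F(j)=L(X',Y_{\le j}),\qquad F'(j)=L(WX'',Y(j,n']),$$
and define
$$\mathcal C(t)=\{j:F(j)+F'(j)\ge M(W)-t\ell\}.$$

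**Lemma 11.** $P\big(|\mathcal C(4A+1)|>e^{\kappa\ell}\big)\le24\eta+o(1)$.

*Proof.* Put $t=4A+1$. We show that, when $\mathcal C(t)$ is large, a fresh word with law $\mu^{J_e}$ finds a high-scoring partner along some near-optimal alignment. Lemma 10 limits how often this can happen.

**Step 1: most strips are regular.**

For each $j\in\mathcal C(t)$, choose an optimal cut of $(w_1\cdots w_kX'',Y(j,n'])$. Let $y_1,\dots,y_k$ be the pieces facing the strips, and put $y=y_1\cdots y_k$. For every word $x$,
$$M(x)\ge M(W)-t\ell-\sum_iL(w_i,y_i)+L(x,y).\tag{20}$$

For large $n$, there are at most $n^2$ ways to choose a subword $y$ of $Y_{\le n'}$ of length at most $H$ and cut it into $k$ pieces. By bounded differences, with probability $1-o(1)$ all these choices satisfy
$$\sum_i\big|L(w_i,y_i)-g(R,|y_i|)\big|+\Delta(y)\le C\sqrt k\,\ell,\tag{21}$$
where $C$ does not depend on $k$. We work on this event, and on the event that the $o_P(\ell)$ errors are small.

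Suppose that $|y|>Au$. Average (20) over $x=W_{Au}$, using only the first $Au$ letters of $y$. With Lemma 10(b), this gives $(\gamma-\alpha_2)Au\le u+C\sqrt k\,\ell$. That is false for large $k$. Hence $|y|\le Au\le H$.

Now average (20) over $x=W_{|y|}$. By (21), Lemma 10(b) and superadditivity of $\hat g$,
$$\sum_ig(R,|y_i|)\ge\gamma|y|-\psi(|y|-u)-C\sqrt k\,\ell\ge\sum_i\hat g(R,|y_i|)-C\sqrt k\,\ell.$$

Call a length *allowed* if it lies within $\varepsilon\ell$ of $[\sigma_-R,\sigma_+R]$. Call $y_i$ *regular* if its length is allowed and $L(w_i,y_i)\le g(R,|y_i|)+\ell$. The function $\hat g(1,\cdot)-g(1,\cdot)$ is convex on each side of 1. It is therefore bounded away from zero outside any neighbourhood of $[\sigma_-,\sigma_+]$. So for large $k$, each $j\in\mathcal C(t)$ has at least $9k/10$ regular pieces.

**Step 2: truncated couplings.**

For an allowed length $d$, put $e=+$ if $d>\rho_+R$, put $e=-$ if $d<\rho_-R$, and put $e=0$ otherwise. The slopes of $g(\cdot,d)$ are at least $\alpha_2$ on $[0,d]$ and at most $\alpha_1$ on $[d,\infty)$. Hence
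$$g(R_e,d)-g(R,d)\ge\psi(R_e-R)-O(1).\tag{22}$$

For small $\varepsilon$, the integer $\lfloor d/J_e\rfloor$ lies in the range of Corollary 9(b). Take $J_e$ independent copies of the corresponding coupling, and pad the second word to length $d$ with fresh letters.

Consider the density of this coupling with respect to $\mu^{J_e}\otimes q^d$. Set it to zero unless it is at most $\exp(2\eta GJ_e)$ and
$$L(x,y)\ge g(R_e,d)+GJ_e/2.\tag{23}$$
Call the result $f_y(x)$. All integrals below are in $x$, with respect to $\mu^{J_e}$.

Under the coupling, the log-density has mean at most $\eta GJ_e$. The sum of the $J_e$ scores has mean at least $g(R_e,d)+(G-1)J_e$. Both are sums of bounded independent terms. By Hoeffding's inequality, the discarded mass is exponentially small in $\ell$, at a rate independent of $\varepsilon$. For small $\varepsilon$ we therefore have
$$f_y\le e^{\kappa\ell/2},\qquad\int f_y\le1,\qquad E_{y\sim q^d}f_y(x)\le1,\qquad q^d\Big\{y:\int f_y<\tfrac12\Big\}\le e^{-\varepsilon\ell}.\tag{24}$$

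**Step 3: a second-moment covering argument.**

Let $N=\lceil e^{\kappa\ell/2}\rceil$. Consider $N$ disjoint subwords of $Y_{\le n'}$, each of length at most $H$ and cut into $k$ pieces. Denote the pieces by $y_{a,i}$, where $a\le N$ and $i\le k$. Call a piece of allowed length *spoiled* if $\int f_{y_{a,i}}<1/2$, or if
$$\sum_{a'<a:\ |y_{a',i}|=|y_{a,i}|}\int f_{y_{a,i}}f_{y_{a',i}}>Ne^{\varepsilon\ell}.$$

Fix all the endpoints and reveal the pieces in order. By (24) and Markov's inequality, each is spoiled with conditional probability at most $2e^{-\varepsilon\ell}$. The probability that some choice of endpoints gives at least $Nk/10$ spoiled pieces is therefore at most
$$\Big[(n'+1)(H+1)^k\,2^k\,(2e^{-\varepsilon\ell})^{k/10}\Big]^N.$$
This is $o(1)$ once $\varepsilon c_0k>20$. We work on the complementary event.

Suppose that $|\mathcal C(t)|>e^{\kappa\ell}$. Choose $N$ of its points at mutual distances greater than $H$, and take their pieces from Step 1. At least four fifths of these pieces are regular and unspoiled. So for at least half of the indices $i$, at least $N/2$ of the pieces $y_{a,i}$ are regular and unspoiled.

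Fix such an $i$. Some $N'\ge N/(2H+2)$ of these pieces have a common length $d$, and hence a common $e$. Let $f$ be the sum of their functions $f_y$. Then
$$\int f\ge N'/2,\qquad\int f^2\le N'e^{\kappa\ell/2}+2N'Ne^{\varepsilon\ell}.$$
By Cauchy–Schwarz, $\mu^{J_e}(f>0)\ge e^{-2\varepsilon\ell}$ for large $n$.

Let $W^{i\to x}$ be $W$ with strip $i$ replaced by $x$. If $f(x)>0$, then (20), (22), (23), regularity and Lemma 10(b) give
$$M(W^{i\to x})\ge m(u_e)+GJ_e/2-(t+1)\ell-o_P(\ell).$$

The left side depends on $J_e$ independent blocks of $x$, and each changes it by at most $n_0$. A level that it reaches with probability at least $e^{-2\varepsilon\ell}$ thus exceeds its mean by at most $n_0\sqrt{J_e\varepsilon\ell}$. For small $\varepsilon$ this is at most $\ell$. Define
$$D_{i,e}=\int M(W^{i\to x})-m(u_e).$$
By the choice of $K$, we obtain $D_{i,e}\ge GJ_e/4$. Therefore, outside an event of probability $o(1)$,
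$$1\{|\mathcal C(t)|>e^{\kappa\ell}\}\le\frac2k\sum_{i,e}1\{D_{i,e}\ge GJ_e/4\}.\tag{25}$$

**Step 4: such gains are rare.**

Lemma 10(a) gives $ED_{i,e}\le o(1)$. Lemma 10(c) and concentration in $W$ give $D_{i,e}\ge-\eta GJ_e-o_P(\ell)$. Markov's inequality now gives
$$P(D_{i,e}\ge GJ_e/4)\le4\eta+o(1).$$
There are $3k$ pairs $(i,e)$, so (25) proves the lemma. ∎

### 7.4 A constant run lowers the score

Let $\Omega=\{|\mathcal C(4A+1)|\le e^{\kappa\ell}\}$. We first show that
$$P\big(\Omega\text{ holds and }Y(j,j+A\ell]\text{ is atypical for some }j\in\mathcal C(1)\big)\le e^{-\kappa\ell}.\tag{26}$$

Fix $j$ and resample $Y(j,j+A\ell]$. Each value of $F+F'$ changes by at most $A\ell$. The new sets $\tilde{\mathcal C}$ therefore satisfy
$$\mathcal C(1)\subset\tilde{\mathcal C}(2A+1)\subset\mathcal C(4A+1).$$
The resampled configuration has the original law and is independent of the old window. Summing over $j$, the probability in (26) is at most
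$$e^{-2\kappa\ell}\sum_jP\big(j\in\mathcal C(2A+1),\ |\mathcal C(2A+1)|\le e^{\kappa\ell}\big)\le e^{-\kappa\ell}.$$

Now take an optimal cut
$$M(c^\ell W)=F(j)+L\big(c^\ell,Y(j,j+d]\big)+F'(j+d).$$
The middle term is at most $\ell$, the function $F'$ is nonincreasing, and $M(c^\ell W)\ge M(W)$. Hence $j\in\mathcal C(1)$.

Suppose the window $Y(j,j+A\ell]$ is typical, and put $d'=\min(d,A\ell)$. Replace $c^\ell$ by a fresh word $W_{d'}$, align it with $Y(j,j+d']$, and average over that word. By (16) and concentration in $W$,
$$m(u+d')\ge F(j)+F'(j+d)+\gamma d'-\tfrac14\zeta\ell-o_P(\ell).$$
Lemma 10(b) bounds the left side by $m(u+\ell)+\psi(d'-\ell)+o_P(\ell)$. Thus
$$M(c^\ell W)-m(u+\ell)\le L\big(c^\ell,Y(j,j+d]\big)-\hat g(\ell,d')+\tfrac14\zeta\ell+o_P(\ell)\le-\tfrac12\zeta\ell+o_P(\ell).$$
For $d\le A\ell$, the last inequality is (16). For $d>A\ell$, it follows from $\hat g(\ell,A\ell)\ge2\ell$.

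By Lemma 11 and (26), the window is typical with probability at least $1-24\eta-o(1)$. In all cases,
$$M(c^\ell W)\le M(W)+\ell\le m(u+\ell)+\ell+o_P(\ell).$$
Taking expectations and using $\eta<\zeta/200$, we get for large $n$
$$EM(c^\ell W)-Em(u+\ell)\le\Big(-\tfrac12\zeta(1-24\eta)+24\eta+o(1)\Big)\ell\le-\tfrac14\zeta\ell.$$
This contradicts Lemma 10(a). So (H) is false, $\liminf\operatorname{Var}L_n/n>0$, and Theorem 1 is proved. ∎
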